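\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\hN}{\hat{\mathcal N}}
\newcommand{\hD}{\hat{\mathcal D}}
\newcommand{\tD}{\tilde{\mathcal D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{Instance-Optimal Quantum Two-Sample Tests}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
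In the worst case, testing whether two unknown quantum states are equal or far in trace distance costs the same as certifying one state against a known reference. Instance-optimal bounds have been available only for certification. We determine the local minimax separation of the two-sample problem up to absolute constants, for every spectrum, in every dimension including infinite, and with at least as many copies of the reference as of the tested state. First, we show that the separation is the certification rate plus an explicit term governed by the part of the spectrum that the reference copies cannot resolve. Second, we construct one test, using neither the spectrum nor the dimension, that attains this rate for all states. It is built from an unbiased estimator of $\det(I+u\rho+v\sigma)$ whose covariance we compute exactly. Third, we show that the two problems are polynomially separated: whatever accuracy certification reaches with $n$ copies, two-sample testing reaches up to a constant with $n^{6/5}$ copies, and the exponent $6/5$ is sharp.
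\end{abstract}

\section{Introduction}
Given $n$ copies of a quantum state $\rho$ and $m\ge n$ copies of a state $\sigma$, both unknown, the quantum two-sample (or closeness) problem asks for a joint measurement that decides between $H_0:\rho=\sigma$ and $H_1:\norm{\rho-\sigma}_1\ge\eps$. It arises whenever one device is compared with another whose output has no classical description. If $\sigma$ is known, the problem is called \emph{certification}. For $d$-dimensional states, both problems need $\Theta(d/\eps^2)$ copies in the worst case \citep{OW,BOW}.

The worst case is the maximally mixed state, and it says little about states whose eigenvalues decay. This has led to instance-optimal bounds for certification, in the spirit of \citet{VV}. They are known up to logarithmic factors and a truncation of the spectrum, for single-copy measurements \citep{CLO,CHLL} and for joint measurements \citep{OWad}. These tests project onto eigenspaces of $\sigma$, so they cannot be used when $\sigma$ is unknown. For discrete distributions, \citet{DK} and \citet{LCS} treated the two-sample case by first estimating the large probabilities from a sample. That step has no dimension-free quantum analogue, since even one eigenvector in $\C^d$ takes order $d$ copies to learn.

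To our knowledge, the instance-optimal two-sample problem has remained open. The best spectrum-dependent guarantee is that of \citet[Corollary 1.6]{BOW}, which gives the separation
\begin{equation}\label{eq:bow}
\inf_{J\ge0}\Big\{\sqrt{J/n}+\sum_{i>J}p_i\Big\},
\end{equation}
where $p_1\ge p_2\ge\cdots$ are the eigenvalues of $\sigma$. \citet{LT} remove the dimension from invariant problems on states of exactly low rank, and leave approximately low rank open. \citet{SST} ask whether certification and two-sample testing separate as they do classically. As the worst-case rates agree in trace distance, they study fidelity.

To describe our results, we introduce the local minimax framework. Let $\eps^*_{n,m}(\sigma)$ be the infimum of all $\eps$ for which some test on $\rho^{\otimes n}\otimes\sigma'^{\otimes m}$ has the following property: for every $\sigma'$ unitarily equivalent to $\sigma$, it accepts with probability at least $2/3$ if $\rho=\sigma'$, and rejects with probability at least $2/3$ if $\norm{\rho-\sigma'}_1\ge\eps$. Such a test may know the spectrum of $\sigma$, but not its eigenvectors. Let $\eps^*_{n,\infty}(\sigma)$ be the same quantity when $\sigma$ is known. We call a test \emph{instance-optimal} if it attains $\eps^*_{n,m}(\sigma)$ up to constants for all $\sigma$ at once.

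\subsection*{Contributions}
\emph{(i)} In Theorem~\ref{thm:main} we determine $\eps^*_{n,m}(\sigma)$, up to absolute constant factors in the separation and in $m$. It is the certification rate plus a term of the form \eqref{eq:bow} with $J/n$ replaced by $J\omega_m/n$. Here $\omega_m\le1$ is an explicit measure of the spectral mass that $m$ copies leave unresolved.

\medskip\noindent
\emph{(ii)} Corollary~\ref{cor:poly} gives the rates for $p_i\asymp i^{-\beta}$. With $m=n$, they improve on \eqref{eq:bow} for every $\beta>1$, and they are polynomially slower than certification exactly when $\beta<(5+\sqrt{17})/4$. Corollary~\ref{cor:price} finds the largest gap between the two problems over all states.

\medskip\noindent
\emph{(iii)} In Section~\ref{sec:stat} we estimate the whitened discrepancy $\tr[((\sigma+tI)^{-1}(\rho-\sigma))^2]$ without learning any eigenvector. One measurement serves all $t$, and the variance does not depend on the dimension (Theorems~\ref{thm:moments} and \ref{thm:var}).

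\medskip\noindent
\emph{(iv)} In Sections~\ref{sec:oracle} and \ref{sec:adapt} we combine these estimates into an instance-optimal test. Adapting to the unknown spectrum costs no logarithmic factor.

\medskip
Ridge whitening, with noise measured by an effective dimension and the ridge ranging over a dyadic grid, is a technique from kernel two-sample testing \citep{HBM,HSL}. Our estimator is a quantum $U$-statistic \citep{GB} of unbounded order. Its coefficients lie in the commutative Bethe subalgebra of \citet{MTV}. The splitting of $\rho-\sigma$ by eigenvalue size follows \citet{CLO}.

The lower bounds use the quantum Ingster--Suslina method of \citet{OWad}, and hide a light perturbation behind heavier eigenvalues, as in the classical bound of \citet{CDVV}. Jucys--Murphy elements were used to compare mixtures of states by \citet{FOW}. Closest to Lemmas~\ref{lem:dom} and \ref{lem:hide} is a recent preprint on independence testing in Hellinger distance \citep{Indep}, which conceals a signal block among decoy copies and proves a per-copy bound on typical Schur--Weyl sectors. We need such a bound for an arbitrary spectrum, and we combine it with the Hammersley-process estimate of \citet{BGM}.

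\section{Definitions \& Notation}
States act on a separable complex Hilbert space $\cH$ of dimension at least two. We write $\norm\cdot_1$ and $\norm\cdot_2$ for the trace and Hilbert--Schmidt norms, and $e_k(A)$ for the $k$th elementary symmetric polynomial in the eigenvalues of $A$. The group algebra $\C[S_\ell]$ acts on $\cH^{\otimes\ell}$ by permuting factors. The constants $c,C$ and those hidden in $\lesssim,\gtrsim,\asymp$ are absolute unless stated otherwise.

Let $\Delta:=\rho-\sigma$. Let $p_1\ge p_2\ge\cdots$ be the eigenvalues of $\sigma$, padded with zeros, and let $\tau(J):=\sum_{i>J}p_i$. For $t>0$, define $G_t:=(\sigma+tI)^{-1}$ and
\[
\cN(t):=\sum_i\frac{p_i}{p_i+t},\qquad \cS(t):=\sum_i\frac{p_i}{(p_i+t)^2},\qquad \cD_t:=\prod_i\Big(1+\frac{p_i}t\Big).
\]
Thus $\cN$ is the effective dimension and $\cS=-\cN'$. For real $m>0$, define
\[
\lambda_m:=\inf\{t>0:\cS(t)\le m\},\qquad \omega_m:=m\lambda_m^2 .
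\]
Then $\omega_m=\sum_ip_i\lambda_m^2/(p_i+\lambda_m)^2$ if $\lambda_m>0$. Hence $\omega_m\le1$, and $\omega_m$ decreases to $0$ as $m\to\infty$. Elementary properties of these quantities are collected in Lemma~\ref{lem:basic}.

\section{Local minimax separation}
The separation is described by two terms:
\[
a_n:=\frac1{\sqrt n}\left(\int_{1/n}^\infty\cN(t)^{4/3}t^{-1/3}\,dt\right)^{3/4},\qquad
b_{n,m}:=\inf_{J\ge0}\left\{\sqrt{\frac{J\omega_m}n}+\tau(J)\right\},
\]
where $J$ ranges over integers.

\begin{theorem}[Local minimax separation boundary]\label{thm:main}
There are absolute constants $c,C>0$ such that, for every state $\sigma$ and all integers $1\le n\le m$,
\[
c\,(a_n+b_{n,Cm})\le\eps^*_{n,m}(\sigma)\le C\,(a_n+b_{n,cm}),\qquad c\,a_n\le\eps^*_{n,\infty}(\sigma)\le C\,a_n .
\]
The upper bound on $\eps^*_{n,m}(\sigma)$ is attained by a test that depends only on $n$ and $m$.
\end{theorem}

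\begin{remark}
(i) The term $b_{n,m}$ is the cost of not knowing the eigenvectors. Eigenvalues below $\lambda_m$ cannot be told apart, and their mass $\omega_m$ acts as noise for any perturbation among them.

(ii) If $\sigma$ has $d$ equal nonzero eigenvalues, then $a_n\asymp\min\{1,\sqrt{d/n}\}\ge b_{n,m}$, which is the worst-case rate. In general, the statement for $m=\infty$ removes the logarithms and truncations from the bounds of \citet{OWad}.

(iii) The constants multiplying $m$ appear because $\omega_m$ can fall abruptly. In the example above, $\omega_m=(1-\sqrt m/d)_+^2$.
\end{remark}

\begin{corollary}[Polynomial decay]\label{cor:poly}
Suppose $p_i\asymp i^{-\beta}$ for all $i\ge1$, with $\beta>1$. For $2\le n\le m$, with constants depending on $\beta$ and on those in the hypothesis,
\[
\eps^*_{n,\infty}\asymp\begin{cases}n^{-(\beta-1)/\beta},&\beta<2,\\ n^{-1/2}(\log n)^{3/4},&\beta=2,\\ n^{-1/2},&\beta>2,\end{cases}
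\qquad
\eps^*_{n,m}\asymp\eps^*_{n,\infty}+\Big(n\,m^{\frac{\beta-1}{\beta+1}}\Big)^{-\frac{\beta-1}{2\beta-1}} .
\]
In particular, $\eps^*_{n,n}\asymp n^{-\frac{2\beta(\beta-1)}{(\beta+1)(2\beta-1)}}$ if $\beta<\frac{5+\sqrt{17}}4$, and $\eps^*_{n,n}\asymp n^{-1/2}$ otherwise.
\end{corollary}

For comparison, \eqref{eq:bow} is of order $n^{-(\beta-1)/(2\beta-1)}$. At $\beta=2$, the exponents of \eqref{eq:bow}, of two-sample testing and of certification are $1/3$, $4/9$ and $1/2$.

\begin{corollary}[Price of an unknown reference]\label{cor:price}
If $\dim\cH=\infty$ and $n\le m\le n^{6/5}$, then
\[
\sup_\sigma\frac{\eps^*_{m,m}(\sigma)}{\eps^*_{n,\infty}(\sigma)}\asymp\left(\frac{n^{6/5}}m\right)^{5/12}.
\]
\end{corollary}

\section{Determinant test}
In this section $n\le m$ are positive reals, and $\cH$ has finite dimension until Theorem~\ref{thm:adapt}. A \emph{run} consists of $\mathrm{Poisson}(n)$ copies of $\rho$ and, independently, $\mathrm{Poisson}(m)$ copies of $\sigma$.

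\subsection{Test statistic}\label{sec:stat}
For a set $S$ of copies in a run, let $\alpha_S:=\sum_\pi\operatorname{sgn}(\pi)\pi$, where $\pi$ ranges over the permutations of $S$. Let $S_\rho$ and $S_\sigma$ be the copies of $\rho$ and of $\sigma$ in $S$. Define
\[
D(u,v):=\sum_S\Big(\frac un\Big)^{|S_\rho|}\Big(\frac vm\Big)^{|S_\sigma|}\alpha_S,\qquad\alpha_\emptyset:=1 .
\]

\begin{theorem}[Moments]\label{thm:moments}
The coefficients of the polynomial $D$ are commuting positive elements of the group algebra. Let $A=I+u\rho+v\sigma$ and $A'=I+u'\rho+v'\sigma$ be invertible, with $u,v,u',v'$ real, and let $M=uu'\rho/n+vv'\sigma/m$. Then $\E D(u,v)=\det A$ and
\begin{equation}\label{eq:second}
\E[D(u,v)D(u',v')]=\det A\,\det A'\sum_{k\ge0}k!\,e_k(A^{-1}A'^{-1}M).
\end{equation}
\end{theorem}

We measure all coefficients at once, and from now on regard $D$ as a classical random polynomial with nonnegative coefficients. Since $k!\,e_k(K)\le(\tr K)^k$ for $K\ge0$, equation \eqref{eq:second} and Chebyshev's inequality give
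\begin{equation}\label{eq:pilot}
\E D(0,1/t)=\cD_t,\qquad P\Big\{\Big|\frac{D(0,1/t)}{\cD_t}-1\Big|>\frac12\Big\}\le\frac{8\cS(t)}m\quad\text{if }\cS(t)\le\frac m2 .
\end{equation}
This is how the threshold $\lambda_m$ enters the upper bound.

Let $D$ and $\tilde D$ come from two independent runs. Put $F_t(s):=D(s/t,(1-s)/t)$, define $\tilde F_t$ from $\tilde D$ in the same way, and let
\[
U_t:=-[s^2]\,F_t(s)\tilde F_t(-s),
\]
where $[s^2]$ extracts the coefficient of $s^2$. The product has mean $\cD_t^2\det(I-s^2(G_t\Delta)^2)$. Therefore $\hat H_t:=t^2U_t/\cD_t^2$ is unbiased for
\[
H_t:=t^2\tr(G_t\Delta G_t\Delta)=\sum_{i,j}\frac{t^2|\Delta_{ij}|^2}{(p_i+t)(p_j+t)},
\]
where the entries are taken in an eigenbasis of $\sigma$.

\begin{theorem}[Variance]\label{thm:var}
Let $t$ range over a finite set on which $nt\ge1$ and $\cS(t)\le m/4$. Define $\eta_t^2:=\cS(t)/m+1/(nt)$ and $\nu_{t,t'}:=tt'\tr(G_tG_{t'}(\rho+\sigma))/n$. For all $c_t\ge0$,
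\[
\sd\Big(\sum_tc_t\hat H_t\Big)\lesssim\Big(\sum_{t,t'}c_tc_{t'}\nu_{t,t'}^2\Big)^{1/2}+\sum_tc_t\Big(\eta_t(H_t+\nu_{t,t})+\sqrt{\frac{tH_t}n}\Big).
\]
\end{theorem}

\subsection{Oracle test}\label{sec:oracle}
Fix a sufficiently small absolute constant $\kappa>0$, assume $n\ge\kappa^{-2}$, and let
\[
\Lambda:=\{2^{-j}:j\ge0,\ 2^{-j}\ge1/(\kappa^2n)\}.
\]
A \emph{tuning} consists of a point $t_*\in\Lambda$ and positive numbers $\hN_t,\hD_t$ for $t\in\Lambda$. It determines the set
\[
\Lambda_0:=\big\{t\in\Lambda:t\ge\max\{t_*,\hN_{t_*}/(\sqrt\kappa\,m)\}\big\}.
\]
We call the tuning \emph{admissible} if the following hold.

\medskip\noindent
$(A_1)$ $\cS(t_*)\le192\kappa m$. Moreover, $\cS(t_*)>\kappa m$ unless $t_*=\min\Lambda$.

\smallskip\noindent
$(A_2)$ $\cN(t)\le\hN_t\le13\cN(t)$ and $\frac12\le\hD_t/\cD_t\le2$ for all $t\in\Lambda_0\cup\{t_*\}$.

\medskip\noindent
An oracle that knows the spectrum can use the exact values of $\cN(t)$ and $\cD_t$, with $t_*$ the largest $t\in\Lambda$ such that $\cS(t)>\kappa m$, or $\min\Lambda$ if there is none. For $t\in\Lambda_0$, define
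\[
r_t:=(t\hN_t^2)^{2/3},\qquad R:=\sum_{t\in\Lambda_0}r_t,\qquad\gamma_t:=\frac{\hN_t}{r_t/R+1/(nt)} .
\]
Put $\hat a:=R^{3/4}/\sqrt n$ and $\hat B:=t_*\min\{mt_*,\hN_{t_*}\}$. The test computes
\[
T_1:=\sum_{t\in\Lambda_0}\gamma_t\frac{t^2U_t}{\hD_t^2},\qquad T_2:=\frac{t_*^2U_{t_*}}{\hD_{t_*}^2},
\]
and rejects if $T_1>C_0\hat a^2$ or $T_2>C_0\hat B/n$, where $C_0$ is a large absolute constant. The first statistic covers the eigenvalues above $t_*$, and the second covers the rest.

\begin{theorem}[Critical region--Oracle]\label{thm:level}
If the tuning is admissible and $\rho=\sigma$, the test rejects with probability at most $0.1$.
\end{theorem}

\begin{theorem}[Separation boundary--Oracle]\label{thm:power}
If the tuning is admissible and $\norm\Delta_1\ge C(a_n+b_{n,\kappa m})$, the test rejects with probability at least $0.9$.
\end{theorem}

\subsection{Adaptation}\label{sec:adapt}
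We now compute a tuning from two further runs, using only their copies of $\sigma$. Let $\tD_t$ and $\hD_t$ be the values of $D(0,1/t)$ in the first and the second of these runs. Let $t_*$ be the largest $t\in\Lambda$ such that
\[
\tilde W_t:=\log\frac{\tD_t\tD_{4t}}{\tD_{2t}^2}>10\kappa mt,
\]
or $\min\Lambda$ if there is none. Set $\hN_t:=3+2\log(\hD_t/\hD_{2t})$.

\begin{theorem}[Tuning--adaptation]\label{thm:tuning}
For every $\sigma$, this tuning is admissible with probability at least $0.9$.
\end{theorem}

\begin{theorem}[Separation boundary--adaptation]\label{thm:adapt}
For all integers $1\le n\le m$ there is a test on $n$ copies of $\rho$ and $m$ copies of $\sigma$ with the following property. On every separable $\cH$ and for all states $\rho,\sigma$, it accepts with probability at least $2/3$ if $\rho=\sigma$, and rejects with probability at least $2/3$ if $\norm\Delta_1\ge C(a_n+b_{n,cm})$.
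\end{theorem}

\section{Discussion}
We have determined, state by state, the separation at which two unknown quantum states can be compared in trace distance, and we have given one test that attains it. The agreement between certification and two-sample testing in the worst case does not persist locally.

Several questions remain. (i) Our bounds count copies only, and we have not shown that the coefficients of $D$ can be measured by a small circuit. (ii) We have assumed $m\ge n$ and a constant error probability. The sharp dependence on a vanishing error probability is not addressed. (iii) The measurement is entangled across many copies. Under single-copy measurements the dimension can be expected to reappear, and the local rate is open.

\section{Proofs}

\subsection{Proof of Theorem~\ref{thm:main}}
The upper bound on $\eps^*_{n,m}$ is Theorem~\ref{thm:adapt}. A tester who knows $\sigma$ can prepare copies of it, so $\eps^*_{n,\infty}\le\eps^*_{n,m}$ for all $m$. As $b_{n,m}\to0$ when $m\to\infty$, this gives $\eps^*_{n,\infty}\lesssim a_n$. It remains to prove the lower bounds.

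We work in an eigenbasis of $\sigma$. A \emph{sign block} of amplitude $h$ on an index set of even size $k$ is the matrix $hVZV^*$ on those coordinates, where $V$ is Haar distributed on $U(k)$ and $Z=\operatorname{diag}(1,-1,\dots,1,-1)$.

\medskip\noindent\underline{\emph{Step 1: $\eps^*_{n,\infty}\gtrsim n^{-1/2}$.}}
Let $\rho=\sigma+\Delta$ be a random state supported on the support of $\sigma$, and let $\Delta'$ be an independent copy of $\Delta$. H\"older's inequality gives $\norm A_1\le\norm{\varsigma^{-1/4}A\varsigma^{-1/4}}_2$ for a state $\varsigma$ and $A$ supported on its support. With $\varsigma=\sigma^{\otimes n}$ we obtain
\begin{equation}\label{eq:IS}
\norm{\E\rho^{\otimes n}-\sigma^{\otimes n}}_1^2\le\E(1+Y)^n-1\le\E e^{nY}-1,\qquad Y:=\tr(\sigma^{-1/2}\Delta\sigma^{-1/2}\Delta'),
\end{equation}
because $1+Y=\tr(\sigma^{-1/2}\rho\sigma^{-1/2}\rho')\ge0$. If the left side is at most $1/4$, no test has both errors at most $1/3$.

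Let $\theta=c/\sqrt n$ with $c$ small. If $p_1\le3/4$, split the eigenvalues into two groups to write $\sigma=\sigma_1+\sigma_2$ with $\tr\sigma_1,\tr\sigma_2\ge1/4$. Take $\Delta=\theta(\sigma_1/\tr\sigma_1-\sigma_2/\tr\sigma_2)$. Then $\norm\Delta_1=2\theta$ and $Y\le8\theta^2$, so \eqref{eq:IS} applies.

If $p_1>3/4$, obtain $\rho$ by rotating the first two eigenvectors through the angle $\theta$. Then $\norm\Delta_1=2(p_1-p_2)\sin\theta\ge\sin\theta$. The two states have purifications with overlap at least $\cos\theta$, so $\norm{\rho^{\otimes n}-\sigma^{\otimes n}}_1\le2\sqrt n\,\theta$.

\medskip\noindent\underline{\emph{Step 2: $\eps^*_{n,\infty}\gtrsim a_n$.}}
For $j\in\mathbb Z$, let $t_j=2^j/n$, and let bucket $j$ consist of the $k_j$ indices with $p_i\in[t_j,2t_j)$. Put $\tau_0=\sum_{p_i<1/n}p_i$ and $L=(\sum_{j\ge0}(k_j\sqrt{t_j})^{4/3})^{3/4}$. For $j\ge0$,
\[
\cN(t_j)\sqrt{t_j}\le2\sum_{l\ge0}2^{-|j-l|/2}k_l\sqrt{t_l}+2^{-j/2}\sqrt n\,\tau_0 .
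\]
Young's inequality in $\ell^{4/3}$ then gives $a_n\lesssim L/\sqrt n+\tau_0$.

Choose $u_j\ge0$ with $\sum_{j\ge0}u_j^4\le1$ and $\sum_{j\ge0}u_jk_j\sqrt{t_j}=L$. Let $h_j=cu_j\sqrt{t_j/n}$ for $j\ge0$. Let $h_j=ct_j$ for finitely many $j<0$ whose buckets carry at least half of $\tau_0$, and $h_j=0$ otherwise. Let $\Delta$ be a sum of independent sign blocks of amplitude $h_j$, one on each bucket, with one index omitted from each bucket of odd size. Since $h_j\le t_j$, $\sigma+\Delta$ is a state. Conditioning on $\Delta'$ and applying Lemma~\ref{lem:haar} to each block,
\[
\E e^{nY}\le\exp\Big(C\sum_jn^2h_j^4/t_j^2\Big)\le\exp(2Cc^4).
\]
For small $c$, \eqref{eq:IS} gives $\eps^*_{n,\infty}\ge\norm\Delta_1$. The omitted indices cost at most $\sum_{t_j\le1}h_j\lesssim n^{-1/2}$. Hence $a_n\lesssim\eps^*_{n,\infty}+n^{-1/2}$, and Step 1 completes this step.

\medskip\noindent\underline{\emph{Step 3: $\eps^*_{n,m}\gtrsim b_{n,Cm}$.}}
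Let $M=20n+10m\le30m$, let $K_0$ be a large absolute constant, and write $\lambda=\lambda_{K_0M}$, $\omega=\omega_{K_0M}$ and $b=b_{n,K_0M}$. Since $b\ge b_{n,30K_0m}$, by Step 2 it suffices to show $b\lesssim\eps^*_{n,m}+a_n$. By Lemma~\ref{lem:basic}(iv) we may assume $\lambda>1/n$. Put $w=M\lambda\ge10$ and $N=\cN(\lambda)$. Then $\cS(\lambda)=K_0M$ and $N\ge\lambda\cS(\lambda)=K_0w$. Let $J_0$ be an even integer in $[20N,20N+2]$.

\emph{The perturbation.} Choose $h>0$ with $\sum_i\min(h,p_i)^2=\omega/n$, or $h=1$ if $\sum_ip_i^2\le\omega/n$. Let $E=\sum_i\min(h,p_i)$. We claim that $b\le2E$. If $h=1$, then $E=1\ge b$. Otherwise, with $J=\#\{i:p_i>h\}$, we have $E=Jh+\tau(J)$ and $\omega/n\le hE$. So $\sqrt{J\omega/n}\le E$, and the claim follows.

For $j\ge0$, put an independent sign block of amplitude $c\min(h,p_{2^{j+1}J_0})$ on the indices in $(2^jJ_0,2^{j+1}J_0]$. Keep finitely many nonzero blocks that carry at least half of the total trace norm, and call their sum $\Delta$. Then $\sigma\pm\Delta$ are states, and
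\[
\norm\Delta_2^2\le\frac{c^2\omega}n,\qquad\norm\Delta_1\ge\frac c4\sum_{i>2J_0}\min(h,p_i)\ge\frac c4\Big(E-\sqrt{\frac{2J_0\omega}n}\Big).
\]
Since $\omega\le\lambda N$, Lemma~\ref{lem:basic}(iii) gives $\sqrt{J_0\omega/n}\lesssim N\sqrt{\lambda/n}\lesssim a_n$. Thus $b\lesssim\norm\Delta_1+a_n$, and it remains to prove $\eps^*_{n,m}\ge\norm\Delta_1$.

\emph{The subspace that hides it.} Let $i_0=\#\{i:Mp_i>N\}$. These eigenvalues exceed $\lambda$, so $i_0\le2N\le J_0$. They contribute at most $\sum_{i\le i_0}1/p_i\le2M$ to $\cS(\lambda)$. We can therefore choose a finite set $K=\{i_0+1,\dots,i_1\}$ with $p_{i_1}>0$ that contains all the blocks and contributes at least $K_0M/2$ to $\cS(\lambda)$. Let $x$ be the restriction of $M\sigma$ to these coordinates, with entries $x_1\ge x_2\ge\cdots$, and put
\[
N_K=\sum_i\frac{x_i}{x_i+w},\qquad W=\sum_i\frac{wx_i}{(x_i+w)^2}\ge\frac{K_0w}2,\qquad r=\Big\lfloor N_K+\frac W4\Big\rfloor,\qquad B=\sum_{i>r}x_i .
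\]
We have
\[
N_K+\frac W2\le\sum_i\frac{x_i}{x_i+w/2}\le r+\frac{2B}w ,
\]
and hence $B\ge wW/8\ge M\omega/16$.

Let $\mu$ be the random diagram of Lemma~\ref{lem:shape}. By part (i) of that lemma and the inequalities of Chebyshev and Markov, $\mu$ has more than $r$ rows with probability at most $64/W+8w/W$. This is at most $0.01$ for large $K_0$. Also $x_1\le N$ and $\tr x\le(N+w)N_K\le2N^2$. By part (ii), $\mu$ has more than $J_0$ columns with probability at most $0.01$.

\emph{Indistinguishability.} Take independent Poisson numbers of copies, with means $10n$, $10n$ and $10m$, and label them $\xi=1,-1,0$ respectively. Under the null all copies are in state $\sigma$. Under the alternative a copy is in state $\sigma+\xi\Delta$. In both cases conjugate every copy by one Haar unitary acting on the coordinates in $K$.

All these states are block diagonal, so we may measure whether each copy lies in the span of $K$. By Poisson thinning, the copies outside it are independent of the others and have the same law under both hypotheses. The copies inside, in random order, form the experiments of Lemma~\ref{lem:hide} with $\delta=M\Delta$ and $v=20n/M$. Here $v\norm\delta_2^2\le20c^2M\omega\le320c^2B$. For small $c$, the two hypotheses are thus at total variation distance at most $0.03$.

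With probability at least $0.99$ there are $n$ copies labelled $1$ and $m$ copies labelled $0$. The latter are always in a state unitarily equivalent to $\sigma$. A test with errors at most $1/3$ at separation $\norm\Delta_1$ would therefore distinguish the hypotheses with advantage at least $0.99/3$, a contradiction. \qed

\subsection{Proof of Corollary~\ref{cor:poly}}
Comparison with integrals gives $\cN(t)\asymp t^{-1/\beta}$ and $\cS(t)\asymp t^{-1-1/\beta}$ for $t\le1$, and $\tau(J)\asymp(J+1)^{1-\beta}$. So $a_n^{4/3}\asymp n^{-2/3}(1+\int_{1/n}^1t^{-4/(3\beta)-1/3}dt)$, which gives the first display. Next, $\omega_{cm}\asymp\omega_{Cm}\asymp m^{-(\beta-1)/(\beta+1)}$. The choice $J\asymp(n/\omega_m)^{1/(2\beta-1)}$ balances the two terms in $b_{n,m}$ and gives $b_{n,m}\asymp(\omega_m/n)^{(\beta-1)/(2\beta-1)}$. For $m=n$, the resulting exponent is less than $(\beta-1)/\beta$ for all $\beta>1$. It is less than $1/2$ exactly when $2\beta^2-5\beta+1<0$. \qed

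\subsection{Proof of Corollary~\ref{cor:price}}
Let $q=n^{1/2}m^{-5/12}\ge1$ and $\eps=a_n$. By Theorem~\ref{thm:main}, $a_m\lesssim\eps^*_{m,\infty}\le\eps^*_{n,\infty}\asymp\eps$. By Lemma~\ref{lem:basic}(iii), $t\cN(t)\lesssim\eps\sqrt{nt}$ for $t\ge1/n$. Since $\lambda_{cm}\le(cm)^{-1/2}$ and $t\cN(t)$ is nondecreasing, $\omega_{cm}\lesssim\eps n^{1/2}m^{-1/4}$. Take $J=\#\{i:p_i>q^2/n\}$. Lemma~\ref{lem:basic}(ii) gives $J\lesssim\eps n/q$ and $\tau(J)\lesssim\eps q$. Therefore
\[
b_{m,cm}\lesssim\eps\big(n^{3/2}m^{-5/4}/q\big)^{1/2}+\eps q=2\eps q,
\]
which is the upper bound.

For the lower bound we may assume that $m$ is large. Let $k=\lceil2\sqrt{Cm}\rceil$, $J=\lceil m^{2/3}\rceil$ and $\theta=m^{-1/6}$. Let $\sigma$ have $k$ eigenvalues $(1-\theta)/k$ and $J$ eigenvalues $\theta/J$. All are at most $t=1/(2\sqrt{Cm})$. So $\cS(t)\ge Cm$ and $\omega_{Cm}\ge1/4$, and $b_{m,Cm}\gtrsim\min\{\theta,\sqrt{J/m}\}=\theta$. On the other hand, $\cN(t)\le\min(k,1/t)+\min(J,\theta/t)$ for all $t>0$. This gives $a_n\lesssim(\sqrt k+\sqrt{J\theta})/\sqrt n\asymp m^{1/4}n^{-1/2}=\theta/q$. \qed

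\subsection{Proof of Theorem~\ref{thm:moments}}
Write $\alpha_k$ for $\alpha_S$ with $|S|=k$. It is $k!$ times the projection onto the antisymmetric subspace. So $\alpha_k\ge0$, $\alpha_k^2=k!\,\alpha_k$ and $\tr(\alpha_kX^{\otimes k})=k!\,e_k(X)$. Also $\alpha_k=0$ on $\cH^{\otimes k}$ for $k>\dim\cH$, so all sums below are finite. A $\mathrm{Poisson}(n)$ sample contains $n^k$ ordered $k$-tuples of distinct copies on average. With $Z=A-I$, it follows that
\[
\E D(u,v)=\sum_k\frac1{k!}\tr(\alpha_kZ^{\otimes k})=\det A .
\]
In the product of $D(u,v)$ and $D(u',v')$, split a pair of sets into $\mathsf A=S\setminus S'$, $\mathsf B=S'\setminus S$ and $\mathsf C=S\cap S'$, of sizes $a,b,k$. With $Z'=A'-I$, the same count gives
\[
\E[DD']=\sum_{a,b,k}\frac{\tr[\alpha_{\mathsf A\cup\mathsf C}\,\alpha_{\mathsf B\cup\mathsf C}\,(Z^{\otimes\mathsf A}\otimes Z'^{\otimes\mathsf B}\otimes M^{\otimes\mathsf C})]}{a!\,b!\,k!}=\sum_k\frac{\tr[\Psi_k(Z)\Psi_k(Z')M^{\otimes k}]}{k!},
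\]
where $\Psi_k(Z):=\sum_a\frac1{a!}\tr_{\mathsf A}[\alpha_{\mathsf A\cup\mathsf C}(Z^{\otimes\mathsf A}\otimes I)]$. For every operator $X$,
\[
\tr(\Psi_k(Z)X^{\otimes k})=k!\,[s^k]\det(A+sX)=\det A\cdot\tr(\alpha_k(A^{-1})^{\otimes k}X^{\otimes k}).
\]
Tensor powers span the operators that commute with $S_k$, and $\Psi_k(Z)$ is such an operator. Hence $\Psi_k(Z)=\det A\cdot\alpha_k(A^{-1})^{\otimes k}$, and \eqref{eq:second} follows.

Commutativity goes back to \citet{MTV}; here is a direct argument. The right side of \eqref{eq:second} equals $\int_0^\infty e^{-y}\det(A'A+yM)\,dy$. If $(u,v)$ and $(u',v')$ are linearly independent, then $M=\theta Z+\theta'Z'$ for some scalars $\theta,\theta'$. With $X=A+y\theta'I$ and $X'=A'+y\theta I$, there is a scalar $z$ such that $A'A+yM=X'X+zI$ and $AA'+yM=XX'+zI$. These two matrices have the same determinant. So the commutator $[D,D']$ has mean zero, and by continuity this holds for all arguments.

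Now fix $u/n,v/m,u'/n,v'/m$ and vary $n$ and $m$. It follows that for each $k,l$, the commutator on $k+l$ copies has zero trace against every $\rho^{\otimes k}\otimes\sigma^{\otimes l}$. It commutes with $S_k\times S_l$, so it vanishes. Taking $\dim\cH\ge k+l$ shows that it vanishes in $\C[S_{k+l}]$. \qed

\subsection{Proof of Theorem~\ref{thm:var}}
For an operator $V:\cH\to\cH\oplus\cH$, let $\Phi(V):=\bigoplus_{k\ge0}\sqrt{k!}\,\wedge^kV$, an element of a direct sum of Hilbert--Schmidt spaces. Let $\Omega:=\Phi(0)$. Then
\[
\langle\Phi(V),\Phi(V')\rangle=\sum_kk!\,e_k(VV'^*),\qquad\norm{\Phi(V)}^2\le(1-\norm V_2^2)^{-1}\quad\text{if }\norm V_2<1 .
\]
The map $\Phi$ is holomorphic. By Cauchy's estimates, its derivatives of order at most three are bounded by an absolute constant on $\{\norm V_2\le1/2\}$. For small real $s$, define
\[
V_t(s):=\begin{pmatrix}s\,\rho^{1/2}/\sqrt n\\(1-s)\,\sigma^{1/2}/\sqrt m\end{pmatrix}(\sigma+s\Delta+tI)^{-1}.
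\]
By Theorem~\ref{thm:moments}, the correspondence $1\mapsto\Omega$, $F_t(s)\mapsto\cD_t\det(I+sG_t\Delta)\,\Phi(V_t(s))$ preserves inner products, jointly in $t$ and $s$. It therefore does so for the Taylor coefficients in $s$. Products from independent runs correspond to tensor products.

Fix $t$. Write $G=G_t$, $Q=H_t/t^2$ and $\Phi(V_t(s))=\varphi_0+s\varphi_1+s^2\varphi_2+\cdots$. Then $U_t/\cD_t^2$ corresponds to
\begin{equation}\label{eq:fock}
Q\,\varphi_0\otimes\varphi_0+\varphi_1\otimes\varphi_1-\varphi_2\otimes\varphi_0-\varphi_0\otimes\varphi_2 .
\end{equation}
The expansion $V_t(s)=V_0+sV_1+s^2V_2+\cdots$ has $\norm{V_0}_2^2=\cS(t)/m\le1/4$ and
\[
V_1=L_t-\begin{pmatrix}0\\\sigma^{1/2}G\Delta G/\sqrt m\end{pmatrix},\quad
L_t:=\begin{pmatrix}\rho^{1/2}G/\sqrt n\\-\sigma^{1/2}G/\sqrt m\end{pmatrix},\quad
V_2=\begin{pmatrix}-\rho^{1/2}G\Delta G/\sqrt n\\\sigma^{1/2}(G\Delta G+G\Delta G\Delta G)/\sqrt m\end{pmatrix}.
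\]
We have $\norm{G^{1/2}\Delta G^{1/2}}_2^2=Q$. Also $G\le I/t$, $G^{1/2}\sigma G^{1/2}\le I$ and $G^{1/2}\rho G^{1/2}\le(1+\sqrt Q)I$. With $\zeta=(nt)^{-1/2}\le1$ and $\nu=\nu_{t,t}/t^2$, these give
\[
\norm{L_t}_2^2\le\nu,\qquad\norm{V_1-L_t}_2\le\zeta\sqrt Q,\qquad\norm{V_2}_2\lesssim\zeta(\sqrt Q+Q).
\]
By the chain rule, $\varphi_1=\Phi'(V_0)V_1$ and $\varphi_2=\Phi'(V_0)V_2+\frac12\Phi''(V_0)[V_1,V_1]$. Replacing $V_0$ by $0$ and $V_1$ by $L_t$, and using $\norm{V_0}_2,\zeta\le\eta_t$, we get
\[
\norm{\varphi_0-\Omega}\lesssim\eta_t,\quad\norm{\varphi_1-L_t}\lesssim\eta_t\sqrt{\nu+Q},\quad\norm{\varphi_2-\sqrt2\wedge^2L_t}\lesssim\eta_t(\nu+Q)+\zeta\sqrt Q .
\]
Hence \eqref{eq:fock} equals $Q\,\Omega\otimes\Omega+Y_t$, up to an error of norm $O(\eta_t(\nu+Q)+\zeta\sqrt Q)$, where
\[
Y_t:=L_t\otimes L_t-\sqrt2\,(\wedge^2L_t)\otimes\Omega-\sqrt2\,\Omega\otimes(\wedge^2L_t).
\]
The three terms of $Y_t$ lie in orthogonal subspaces. The operator $K=G_tG_{t'}(\rho/n+\sigma/m)$ has nonnegative eigenvalues, because $G_tG_{t'}\ge0$. Therefore
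\[
\langle Y_t,Y_{t'}\rangle=(\tr K)^2+4e_2(K)\le3(\tr K)^2\le3\nu_{t,t'}^2/(tt')^2 .
\]
Multiply by $c_tt^2$, sum over $t$, and apply the triangle inequality to the errors. \qed

\subsection{Proof of Theorem~\ref{thm:level}}
We bound the moments of $T_1$ and $T_2$ for arbitrary $\rho$, since the bounds are also needed for the power. The constants in this proof do not depend on $\kappa$. Let $\eps=\norm\Delta_1$ and $\mu=\sum_{t\in\Lambda_0}\gamma_tH_t$.

Since $\hN_{t_*}\le13/t_*\le13\kappa^2n\le\sqrt\kappa\,m$, we have $1\in\Lambda_0$. In particular $R\gtrsim1$. For $t\in\Lambda_0$, we have $\cS(t)\le\cN(t_*)/t\le\hN_{t_*}/t$. So the definition of $\Lambda_0$ gives
\begin{equation}\label{eq:eta}
\sum_{t\in\Lambda_0}\eta_t^2\le2\sqrt\kappa+2\kappa^2 .
\end{equation}
For $t\le t'$ we have $tt'\tr(G_tG_{t'}\sigma)\le t\cN(t)$ and $tt'|\tr(G_tG_{t'}\Delta)|\le\eps$. Hence $\nu_{t,t'}\le(2t\cN(t)+\eps)/n$.

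We use two bounds on the weights. The first is $\gamma_t\le R\hN_t/r_t\le g_t:=Rt^{-2/3}\cN(t)^{-1/3}$. As $t\cN(t)$ is nondecreasing and $\cN(t)\ge1/2$,
\[
\sum_{t'\ge t}g_{t'}\lesssim g_t,\qquad g_t\,t\cN(t)\le R\sqrt{r_t},\qquad\sum_tg_t\,t\lesssim R .
\]
The second follows from $y+z\ge y^{3/4}z^{1/4}$. It reads $\gamma_t\le n\hat a\,(nt)^{-1/4}$, so $\sum_t\gamma_t\lesssim n\hat a$. Using $\hat a^2=R^{3/2}/n$, \eqref{eq:eta} and the Cauchy--Schwarz inequality, we obtain
\begin{align*}
\sum_{t,t'}\gamma_t\gamma_{t'}\nu_{t,t'}^2&\lesssim\frac1{n^2}\sum_t(g_t\,t\cN(t))^2+\frac{\eps^2}{n^2}\Big(\sum_t\gamma_t\Big)^2\lesssim\hat a^4+\hat a^2\eps^2,\\
\sum_t\gamma_t\eta_t(H_t+\nu_{t,t})&\lesssim\kappa^{1/4}\mu+\frac Rn\sum_t\eta_t\sqrt{r_t}+\hat a\eps\lesssim\kappa^{1/4}\mu+\hat a^2+\hat a\eps,\\
\sum_t\gamma_t\sqrt{tH_t/n}&\le\sqrt\mu\,\Big(\sum_t\gamma_tt/n\Big)^{1/2}\lesssim\hat a\sqrt\mu .
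\end{align*}
By $(A_2)$, $T_1=\sum_tc_t\hat H_t$ with $\gamma_t/4\le c_t\le4\gamma_t$. Theorem~\ref{thm:var} now yields
\begin{equation}\label{eq:T1}
\mu/4\le\E T_1\le4\mu,\qquad\sd(T_1)\lesssim\kappa^{1/4}\mu+\hat a\sqrt\mu+\hat a^2+\hat a\eps .
\end{equation}
For $T_2$, write $H=H_{t_*}$. We have $t_*^2\cS(t_*)\le\hat B$, $t_*\le2\hat B$ and $\eta_{t_*}\lesssim\sqrt\kappa$. Also $\nu_{t_*,t_*}\le(2\hat B+\eps)/n$. Hence
\begin{equation}\label{eq:T2}
H/4\le\E T_2\le4H,\qquad\sd(T_2)\lesssim\sqrt\kappa\,H+\sqrt{\hat BH/n}+(\hat B+\eps)/n .
\end{equation}
If $\rho=\sigma$, then $\mu=H=\eps=0$, and Chebyshev's inequality proves the theorem for large $C_0$. \qed

\subsection{Proof of Theorem~\ref{thm:power}}
We keep the notation of the previous proof and let $t_0=\min\Lambda_0$. First we show that $\cN(t_0)\ge\cN(t_*)/2$. If $t_0>t_*$, then $t_0<26\cN(t_*)/(\sqrt\kappa\,m)$. By $(A_1)$, $\cN(t_*)-\cN(t_0)\le t_0\cS(t_*)\lesssim\sqrt\kappa\,\cN(t_*)$, which suffices for small $\kappa$.

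\medskip\noindent\underline{\emph{Bounding the trace distance.}}
Fix an integer $J\ge0$, and define
\[
I_t=\{i:t/2<p_i\le t\}\ \ (t\in\Lambda_0,\ t>t_0),\quad I_{t_0}=\{i:t_*<p_i\le t_0\},\quad I_*=\{i\le J:p_i\le t_*\}.
\]
Then $|I_t|\le4\hN_t$ for all $t\in\Lambda_0$. Let $\Delta^{(t)}$ keep the entries $\Delta_{ij}$ with $\min(i,j)\in I_t$. This matrix has rank at most $2|I_t|$, and $\norm{\Delta^{(t)}}_2^2\le4H_t$ because $p_i,p_j\le t$ on its entries. So $\norm{\Delta^{(t)}}_1\le(32\hN_tH_t)^{1/2}$. In the same way, the part of $\Delta$ that belongs to $I_*$ has trace norm at most $(8JH)^{1/2}$.

What is left is $P\Delta P$, where $P$ projects onto a set of indices larger than $J$. As $\tr\Delta=0$,
\[
\norm{P\Delta P}_1\le\tr P\rho+\tr P\sigma=2\tr P\sigma+\tr P\Delta\le2\tau(J)+\norm{\Delta-P\Delta P}_1 .
\]
Since $\sum_t\hN_t/\gamma_t\le2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:split}
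\eps\le2\tau(J)+16\sqrt\mu+6\sqrt{JH}.
\end{equation}

\medskip\noindent\underline{\emph{Bounding the power.}}
Suppose that, for a large constant $C_1$,
\begin{equation}\label{eq:suff}
\eps\ge C_1\Big(\hat a+\tau(J)+\sqrt{J\hat B/n}+J/n\Big).
\end{equation}
By \eqref{eq:split}, either $\mu\gtrsim\eps^2$ or $JH\gtrsim\eps^2$. In the first case, for small $\kappa$ and large $C_1$, \eqref{eq:T1} gives $\sd(T_1)\le\mu/32$, while $C_0\hat a^2\le\mu/8$. In the second case, $H\gtrsim\eps^2/J\gtrsim C_1(\hat B+\eps)/n$. Then \eqref{eq:T2} gives $\sd(T_2)\le H/32$, while $C_0\hat B/n\le H/8$. In both cases the test accepts with probability at most $1/16$.

\medskip\noindent\underline{\emph{Verifying \eqref{eq:suff}.}}
Now $\kappa$ is fixed. Since $r_t\lesssim\int_{t/2}^t\cN(u)^{4/3}u^{-1/3}du$, we have $\hat a\lesssim a_n$. Let $J_1=\#\{i:p_i>1/n\}$. Lemma~\ref{lem:basic} gives $J_1/n+\tau(J_1)\lesssim\cN(1/n)/n\lesssim a_n$. Let $J_2$ attain the infimum in $b_{n,\kappa m}$, and take $J=\min(J_1,J_2)$. Then $\tau(J)+J/n\lesssim a_n+b_{n,\kappa m}$.

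If $t_*=\min\Lambda$, then $\hat B\lesssim\cN(1/n)/n$, so $\sqrt{J\hat B/n}\lesssim a_n$. Otherwise $(A_1)$ gives $t_*\le\lambda_{\kappa m}$. Then $\hat B\le mt_*^2\le\omega_{\kappa m}/\kappa$, so $\sqrt{J\hat B/n}\lesssim b_{n,\kappa m}$. Thus the hypothesis of the theorem implies \eqref{eq:suff}. \qed

\subsection{Proof of Theorem~\ref{thm:tuning}}
Note that $\cS(1)\le1\le\kappa m$. Let $t_a$ be the smallest $t\in\Lambda$ with $\cS(t)\le\kappa m$. Let $t_b$ be the largest $t\in\Lambda$ with $\cS(t)>48\kappa m$, if there is one; then $\cS(t_b)\le192\kappa m$. Define $z(t)=\log(\tD_t/\cD_t)$ and $W_t=\log(\cD_t\cD_{4t}/\cD_{2t}^2)$. Consider the event that
\[
|z(t)|\le1\ \text{ for }t\in\{t_a,2t_a,t_b,2t_b,4t_b\},\qquad z(2^jt_a)\le u_j:=\kappa m2^jt_a\ \text{ for all }j\ge0 .
\]
Since $u_0\ge1/\kappa$, \eqref{eq:pilot} and Markov's inequality show that it has probability $1-O(\kappa)$. We work on this event and write $z_j=z(2^jt_a)$.

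The polynomial $D(0,\cdot)$ has nonnegative coefficients, so $\tilde W_t\ge0$ by the Cauchy--Schwarz inequality. By Lemma~\ref{lem:basic}(v), $W_t\le u_j$ at $t=2^jt_a$. Hence
\[
z_j-2z_{j+1}+z_{j+2}=\tilde W_t-W_t\ge-u_j .
\]
Summing once gives $z_{j+1}-z_j\ge-2-(u_j-u_0)\ge-u_j$. Summing again gives $z_j\ge-u_j$. So $|z_j|\le u_j$ for all $j$, and
\[
\tilde W_t\le u_j+u_j+2u_{j+1}+u_{j+2}=10\kappa mt\qquad\text{for all }t=2^jt_a .
\]
Therefore $t_*<t_a$ or $t_*=\min\Lambda$, which is the second part of $(A_1)$. If $t_b$ exists, Lemma~\ref{lem:basic}(v) gives $\tilde W_{t_b}>12\kappa mt_b-4\ge10\kappa mt_b$. So $t_*\ge t_b$, and the first part of $(A_1)$ holds. If $t_b$ does not exist, that part is immediate.

Now condition on such a $t_*$. Let $\Gamma$ consist of $t_*$, $2t_*$ and all powers of two that are at least $\max\{t_*,\cN(t_*)/(\sqrt\kappa\,m)\}$. As in \eqref{eq:eta}, $\sum_{t\in\Gamma}\cS(t)/m\lesssim\sqrt\kappa$. By \eqref{eq:pilot}, with probability $1-O(\sqrt\kappa)$ we have $\hD_t/\cD_t\in[1/2,3/2]$ for all $t\in\Gamma$. For $t\le1$ with $t,2t\in\Gamma$, Lemma~\ref{lem:basic}(v) then gives $\cN(t)\le\hN_t\le2\cN(t)+5.2\le13\cN(t)$. In particular $\hN_{t_*}\ge\cN(t_*)$, so $\Lambda_0\subset\Gamma$, and $(A_2)$ holds. \qed

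\subsection{Proof of Theorem~\ref{thm:adapt}}
If $n<400\kappa^{-2}$, always accept. Since $a_n\gtrsim n^{-1/2}$, the alternative is empty for large $C$.

Otherwise, apply Sections~\ref{sec:oracle} and \ref{sec:adapt} with means $n/400$ and $m/400$. Accept if $\Lambda_0$ is empty or if the runs ask for more copies than are available. By Markov's inequality, the copies run out with probability at most $0.015$. We have $a_{n/400}\le20a_n$ and $b_{n/400,m'}\le20b_{n,m'}$ for all $m'$. In finite dimension, Theorems~\ref{thm:level}--\ref{thm:tuning} thus bound both errors by $0.215$.

The acceptance operator is an element of $\C[S_{n+m}]$ that does not depend on $\cH$. If $\dim\cH=\infty$, compress $\rho$ and $\sigma$ to the first $k$ vectors of an eigenbasis of $\sigma$ and normalize. As $k\to\infty$, the states converge in trace norm, so the acceptance probabilities converge. The quantities $a_n$ and $\lambda_m$ are continuous in $(p_i)\in\ell^1$. Hence $b_{n,m}$, an infimum of continuous functions, is upper semicontinuous. The theorem follows after doubling $C$. \qed

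\appendix
\section{Technical results}

\begin{lemma}\label{lem:basic}
(i) $\cN$ and $\cS$ are decreasing, while $t\cN(t)$ and $t^2\cS(t)$ are nondecreasing. Also $t\cS(t)\le\cN(t)\le1/t$, and $\cN(t)\ge1/2$ for $t\le1$.

(ii) For $J=\#\{i:p_i>t\}$, we have $J\le2\cN(t)$ and $\tau(J)\le2t\cN(t)$.

(iii) $\cN(t)\sqrt{t/n}\lesssim a_n$ for $t\ge1/n$. In particular, $n^{-1/2}+\cN(1/n)/n\lesssim a_n$ for $n\ge1$.

(iv) If $\lambda_m\le1/n$, then $b_{n,m}\lesssim a_n$.

(v) $\cN(t)/2\le\log(\cD_t/\cD_{2t})\le\cN(t)$ and $t\cS(t)/4\le\log(\cD_t\cD_{4t}/\cD_{2t}^2)\le t\cS(t)$.
\end{lemma}
\begin{proof}
Parts (i) and (ii) follow term by term. For (iii), restrict the integral in $a_n$ to $[t,2t]$. For (iv), use $\omega_m\le\cN(1/n)/n$ and take $J$ from (ii) with $t=1/n$. For (v), the two logarithms equal $\int_t^{2t}\cN(u)\,du/u$ and $\int_t^{2t}(\cN(u)-\cN(2u))\,du/u$. Now use (i) and $u\cS(u)/2\le\cN(u)-\cN(2u)\le u\cS(u)$.
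\end{proof}

\begin{lemma}\label{lem:haar}
Let $Y,Y'$ be independent sign blocks of size $k$ and amplitude $1$, and let $g$ be standard normal. For Hermitian $A$, $\E e^{\tr AY}\le e^{C\norm A_2^2/k}$. Moreover $0\le\E(\tr YY')^s\le C^s\,\E g^s$ for all integers $s\ge0$.
\end{lemma}
\begin{proof}
If $f$ is $L$-Lipschitz on $U(k)$ in the Hilbert--Schmidt norm, then $P\{f\ge\E f+u\}\le e^{-ku^2/(12L^2)}$ \citep{MM}. The function $V\mapsto\tr(AVZV^*)$ has mean zero and $L=2\norm A_2$, which gives the first claim. For the second, take $A=Y'$, so that $\norm A_2^2=k$. The odd moments vanish because $Y$ and $-Y$ have the same law.
\end{proof}

In the remaining lemmas, $x=\operatorname{diag}(x_1,\dots,x_d)$ with $x_1\ge\dots\ge x_d>0$. Let $\mu$ be the Young diagram obtained by measuring the isotypic component of $\mathrm{Poisson}(\tr x)$ copies of $x/\tr x$. By Schur--Weyl duality, $P\{\mu\}=e^{-\tr x}f^\mu s_\mu(x)/|\mu|!$, where $f^\mu$ counts standard tableaux and $s_\mu$ is the Schur polynomial.

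This is also the law of the Robinson--Schensted--Knuth shape of the word in which letter $i$ arrives on $[0,1]$ as a Poisson process of rate $x_i$. The number of rows of that shape is the length of a longest strictly decreasing subsequence. The number of columns is the length of a longest weakly increasing one \citep{Fulton}. Part (i) of the next lemma is the sources-and-sinks bound of \citet{BGM}; we include the short proof.

\begin{lemma}\label{lem:shape}
(i) Let $w>0$. The number of rows of $\mu$ is stochastically at most $X+X'$, where $X$ is a sum of independent Bernoulli variables with means $x_i/(x_i+w)$, and $X'$ is $\mathrm{Poisson}(w)$. The two need not be independent.

(ii) If $N\ge1$, $x_1\le N$ and $\tr x\le2N^2$, then $\mu$ has at least $20N$ columns with probability at most $0.01$.
\end{lemma}
\begin{proof}
(i) Relabel the letters in reverse order, so that we bound strictly increasing subsequences. Let $h_0$ be an independent Poisson counting process of rate $w$. Given $h_{i-1}$, let $s_i$ be the $\{0,1\}$-valued process that is set to $1$ at the arrivals of letter $i$ and to $0$ at the jumps of $h_{i-1}$. Start it from an independent Bernoulli variable with mean $x_i/(x_i+w)$. Put $h_i=h_{i-1}+s_i$. This process is nondecreasing. It jumps when $s_i$ moves from $0$ to $1$, and when $h_{i-1}$ jumps while $s_i=0$.

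If the jumps of $h_{i-1}$ are Poisson of rate $w$, then $s_i$ is a stationary reversible chain. Time reversal exchanges its upward and downward moves, and so it maps the jumps of $h_i$ to a copy of the jumps of $h_{i-1}$. By induction, the jumps of $h_d$ are Poisson of rate $w$. At each arrival of letter $i$ we have $h_i=h_{i-1}+1$. Hence every strictly increasing subsequence has length at most $h_d(1)=\sum_is_i(0)+(h_d(1)-h_d(0))$.

(ii) The expected number of weakly increasing subsequences of length $k$ is
\[
\frac1{k!}[z^k]\prod_i(1-zx_i)^{-1}\le\frac{(2N)^ke^{2N}}{k!},
\]
as one sees by evaluating the product at $z=1/(2N)$. For $k\ge20N$ this is at most $(e/10)^{20N}e^{2N}<0.01$.
\end{proof}

Let $\tr_0$ be the trace on $\C[S_\ell]$ that extracts the coefficient of the identity. For an operator $A$ on $(\C^d)^{\otimes\ell}$, define $[A]:=\sum_\pi\tr(A\pi^{-1})\pi\in\C[S_\ell]$. Then $\tr_0([A]y)=\tr(Ay)$ and $[yA]=y[A]$ for $y\in\C[S_\ell]$, and $[A]\ge0$ if $A\ge0$. If $A$ is an operator on a subset $T$ of the factors, we form $[A]$ in the group algebra of $T$ and embed it in $\C[S_\ell]$. Let $\Pi$ be the central projection onto the diagrams with at most $r$ rows and at most $J_0$ columns.

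\begin{lemma}\label{lem:dom}
Let $A\ge0$ be an operator on the factors in $T$ that is diagonal in the product basis. Let $P$ be a coordinate projection of rank $k$ on a factor $a\notin T$. Then
\[
(k-r)\Pi[A]\le\Pi[P\otimes A]\le(k+J_0)\Pi[A],\qquad\Pi[x\otimes A]\ge\Big(\sum_{i>r}x_i\Big)\Pi[A].
\]
\end{lemma}
\begin{proof}
By linearity, assume that $A$ projects onto the basis vector of a word $(i_b)_{b\in T}$. Then $[A]$ is the sum of the permutations that fix this word. If the letter $l$ is placed at $a$, a coset decomposition shows that this sum is multiplied by $1+\sum_{b:i_b=l}(a\,b)$. Summing over the letters in $P$ gives $[P\otimes A]=(k+X)[A]$. Here $X$ is the sum of the transpositions $(a\,b)$ over those $b$ whose letter lies in $P$.

The element $X$ commutes with $[A]$ and is conjugate to a Jucys--Murphy element. In the representation indexed by a diagram, its eigenvalues are contents (column minus row) of boxes of that diagram \citep{OV}. So $-r\Pi\le\Pi X\le J_0\Pi$, which proves the first claim.

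For the second, write $x=\sum_k(x_k-x_{k+1})P_k$, where $P_k$ projects onto the first $k$ coordinates and $x_{d+1}=0$. Then use $\Pi[P_k\otimes A]\ge(k-r)_+\Pi[A]$.
\end{proof}

\begin{lemma}\label{lem:hide}
Let $\delta=\sum_j\delta_j$ be a finite sum of independent sign blocks on disjoint index sets, with sizes $k_j\ge J_0$ and amplitudes $h_j$, such that $x\pm\delta\ge0$. Let $B=\sum_{i>r}x_i>0$. Draw $\ell\sim\mathrm{Poisson}(\tr x)$, a Haar unitary $U$, and i.i.d.\ symmetric labels $\xi_1,\dots,\xi_\ell\in\{-1,0,1\}$ with $\E\xi_a^2=v$. The tester sees the labels and receives either
\[
(UxU^*/\tr x)^{\otimes\ell}\qquad\text{or}\qquad\bigotimes_{a\le\ell}U(x+\xi_a\delta)U^*/\tr x .
\]
If $v\norm\delta_2^2\le c_0B$ for a small absolute constant $c_0$, then the two cases are at total variation distance at most
\[
0.01+P\{\mu\text{ has more than $r$ rows or more than $J_0$ columns}\}.
\]
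\end{lemma}
\begin{proof}
The averaged states commute with $U^{\otimes\ell}$. By Schur--Weyl duality, we may therefore assume that for each $\ell$ and $\xi$ the test is an element of $\C[S_\ell]$ between $0$ and $1$. Put $X_\ell=[x^{\otimes\ell}]$ and $w_\ell=e^{-\tr x}/\ell!$. With respect to $\tr_0$, the two cases have the densities
\[
\varrho_0=w_\ell X_\ell,\qquad\varrho_\xi=\varrho_0+w_\ell\sum_{S\ne\emptyset}\Big(\prod_{a\in S}\xi_a\Big)A_S,\qquad A_S:=\big[\E\delta^{\otimes S}\otimes x^{\otimes S^c}\big].
\]
Since $\E_\xi\varrho_\xi=\varrho_0$, the projection $1-\Pi$ has the same probability in both cases, namely the one in the statement. It remains to show that $\chi:=\sum_\ell\E_\xi\tr_0|\Pi(\varrho_\xi-\varrho_0)|\le0.02$.

The element $X_\ell$ is central, and $\Pi X_\ell\ge B^\ell\Pi$ by Lemma~\ref{lem:dom}. Define the seminorm $\norm A_X^2:=\tr_0(\Pi AX_\ell^{-1}A^*)$, with the inverse taken on the range of $\Pi$. The Cauchy--Schwarz inequality and the orthogonality of the label products give
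\begin{equation}\label{eq:chi}
\chi^2\le\sum_\ell w_\ell\sum_{s\ge1}\binom\ell sv^s\norm{A_{\{1,\dots,s\}}}_X^2 .
\end{equation}
Expand $\E\delta^{\otimes s}$ over the maps $\beta$ that assign a block to each of the $s$ positions, and let $s_j=|\beta^{-1}(j)|$. Let $P_j$ project onto block $j$, and put $P_\beta=\bigotimes_aP_{\beta(a)}$. Schur--Weyl duality within each block gives $\E\bigotimes_a\delta_{\beta(a)}=y_\beta P_\beta$ for some $y_\beta\in\C[S_s]$. Hence
\[
A_{\{1,\dots,s\}}=\sum_\beta y_\beta R_\beta,\qquad R_\beta:=[P_\beta\otimes x^{\otimes(\ell-s)}]\ge0 .
\]
Apply Lemma~\ref{lem:dom} at each of the first $s$ positions, with $k_j+J_0\le2k_j$. This gives
\[
\Pi R_\beta\le\prod_j(2k_j)^{s_j}\,\Pi[x^{\otimes(\ell-s)}]\le q_\beta\,\Pi X_\ell,\qquad q_\beta:=\prod_j(2k_j/B)^{s_j}.
\]
As $X_\ell$ is central, $\Pi R_\beta X_\ell^{-1}R_\beta\le q_\beta R_\beta$. Therefore
\[
\norm{y_\beta R_\beta}_X^2\le q_\beta\tr_0(R_\beta y_\beta^*y_\beta)=q_\beta(\tr x)^{\ell-s}\norm{y_\beta P_\beta}_2^2=q_\beta(\tr x)^{\ell-s}\prod_j\E(\tr\delta_j\delta_j')^{s_j},
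\]
where $\delta'$ is an independent copy of $\delta$.

Let $\theta_j^2=2Ck_jh_j^2/B$, and let $g,g_1,g_2,\dots$ be independent standard normals. Use Lemma~\ref{lem:haar}, the inequality $(\E g^s)^{1/2}\le\E g^s$, and the triangle inequality over $\beta$. We obtain
\[
\norm{A_{\{1,\dots,s\}}}_X\le(\tr x)^{(\ell-s)/2}\,\E\Big(\sum_j\theta_jg_j\Big)^s=(\tr x)^{(\ell-s)/2}\Big(\frac{2C\norm\delta_2^2}B\Big)^{s/2}\E g^s .
\]
Finally, $\sum_\ell w_\ell\binom\ell s(\tr x)^{\ell-s}=1/s!$ and $(\E g^s)^2\le s!$. So \eqref{eq:chi} gives $\chi^2\le\sum_{s\ge2}(2Cc_0)^s$, which is at most $0.02^2$ for small $c_0$.
\end{proof}

\end{document}
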